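\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{ques}[equation]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title[Compactness and convexity for time-increasing blow-up]{Compactness and convexity for time-increasing blow-up of nonlinear heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study time-increasing solutions of $u_t=\Delta u+a(x)f(u)$ on an arbitrary smooth bounded domain of any dimension. The nonlinearity may be a power, an exponential, or singular at a finite height. Adapting the integral convexity estimate of mean curvature flow, we prove that blow-up never occurs on the boundary. This settles the compactness problem for the touchdown set of the MEMS equation. We then prove a convexity estimate with the sharp logarithmic rate, and show that the solution follows the ordinary differential equation at every singularity, without any symmetry assumption.
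\end{abstract}
\maketitle

\section{\textbf{Introduction}}

This paper proves two structure theorems for the singularities of nonlinear heat equations whose solutions increase in time. They are counterparts of the convexity theorem of Lee--Naff--Zhu \cite{LNZ} for pinched ancient mean curvature flows, and of the estimate of Huisken--Sinestrari \cite{HS99} on which that theorem builds.

Let $\Omega\subset\R^n$, $n\ge1$, be a bounded domain with smooth boundary, and let $a\ge0$ be H\"older continuous on $\overline\Omega$. We consider
\begin{equation}\label{eq:main}
u_t=\Delta u+a(x)f(u)\ \text{ in }\Omega\times(0,T),\qquad u=0\ \text{ on }\partial\Omega\times(0,T).
\end{equation}
Here $f\in C^1([0,b))$ for some $b\in(0,\infty]$. We assume that $f$ is smooth on $(0,b)$, that $f,f'\ge0$ and $f''>0$ there, and that $f(s)\to\infty$ as $s\to b$. We also assume that
\begin{equation}\label{eq:F}
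\delta\,(f')^2\le ff''\le\delta^{-1}(f')^2\quad\text{on }[s_*,b)
\end{equation}
for some $\delta\in(0,1)$ and $s_*\in(0,b)$. Examples are $s^q$ with $q>1$, $e^s$, $e^{s^2}$, $\exp(e^s)$, and $(1-s)^{-q}$ with $q>0$ and $b=1$. The blow-up time of the equation $y'=f(y)$ started at $s$ is
\[
F(s):=\int_s^b\frac{dz}{f(z)}<\infty .
\]

A \emph{time-increasing blow-up solution} is a classical solution of \eqref{eq:main}, continuous on $\overline\Omega\times[0,T)$ with $T<\infty$, such that
\[
0\le u<b,\qquad u_t\ge0,\qquad U(t):=\max_{\overline\Omega}u(\cdot,t)\to b\ \text{ as }t\to T.
\]
Its \emph{blow-up set} $S$ consists of the points $x_0\in\overline\Omega$ such that $u\to b$ along some sequence tending to $(x_0,T)$. The condition $u_t\ge0$ is automatic when $u(\cdot,0)=0$. This is the standard initial condition in the solid fuel ignition model, where $f=e^u$ \cite{BE}, and in the model of an electrostatic MEMS device, where $f=(1-u)^{-2}$ \cite{EGG}. In the second model $a$ is the permittivity profile and $S$ is called the touchdown set.

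\subsection{Compactness of the blow-up set}

Our first theorem keeps singularities away from the boundary.

\begin{thm}\label{thm:compact}
Let $u$ be a time-increasing blow-up solution of \eqref{eq:main}. Then $S$ is a compact subset of $\{x\in\Omega: a(x)>0\}$. Moreover, $C^{-1}(T-t)\le F(U(t))\le C(T-t)$ for some $C$ and all $t$ near $T$.
\end{thm}

The theorem relates to earlier work as follows.
\begin{itemize}
\item Friedman--McLeod \cite{FM} proved compactness for constant $a$ on convex domains. Their reflection argument needs convexity of $\Omega$, and its extensions need monotonicity of $a$ near $\partial\Omega$.
\item For the MEMS equation, compactness of $S$ in $\Omega$ has been a standing hypothesis in the analysis of touchdown; see \cite{EGG}. Guo--Souplet \cite{GS} pointed out that its validity is unknown in most typical cases. They and Esteve--Souplet \cite{ES} gave sufficient conditions for it. The exclusion of interior zeros of $a$ is the main result of \cite{GS} for that equation, and our proof recovers it.
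\item The lower bound in \eqref{eq:F} cannot be omitted. For nonlinearities growing like $s\log^qs$ with $1<q<2$, blow-up can occur on the whole domain \cite{La}.
\end{itemize}

In particular, the compactness hypothesis always holds.

\begin{cor}\label{cor:MEMS}
For every smooth bounded domain, every H\"older continuous profile $a\ge0$ and every $q>0$, the solution of $u_t=\Delta u+a(x)(1-u)^{-q}$ with zero initial and boundary values has no finite-time touchdown point on $\partial\Omega$.
\end{cor}

Here is the idea of the proof. For an ancient mean convex flow with $|A|\le LH$, Lee--Naff--Zhu divide the negative part of the smallest principal curvature by $H^{1-\sigma}$ and estimate a large power of the quotient in integral norm. A Poincar\'e inequality coming from Simons' identity absorbs the reaction term $\sigma|A|^2$. This scheme goes back to \cite{H84,HS99}. We transfer it by the correspondence
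\[
H\leftrightarrow u_t,\qquad A\leftrightarrow\nabla^2u,\qquad |A|^2\leftrightarrow af'(u).
\]
Simons' identity is replaced by an integration by parts on $\nabla^2u$, whose cost is paid by the convexity of $f$. The estimate holds up to the boundary, and it says that $u$ is almost subharmonic where it is large. The Dirichlet condition then excludes blow-up on $\partial\Omega$.

\subsection{Convexity estimate}

Our second theorem describes $u$ near $S$.

\begin{thm}\label{thm:convex}
Let $u$ be a time-increasing blow-up solution of \eqref{eq:main}, and suppose that $a$ is smooth in $\Omega$.
\begin{enumerate}
\item For every $\eps>0$ there is $s_\eps<b$ such that, wherever $u\ge s_\eps$,
\begin{equation}\label{eq:good}
|\nabla^2u|\le\eps f(u)\qquad\text{and}\qquad|\nabla u|^2\le\eps f(u)^2F(u).
\end{equation}
In particular, $u_t/(af(u))\to1$ uniformly as $u\to b$.
\item There is a constant $C$ such that, wherever $u$ is close enough to $b$,
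\[
\nabla^2u\ge-C\,\frac{f(u)}{\log f(u)}\,I .
\]
\end{enumerate}
\end{thm}

For Sobolev subcritical powers, estimates of this kind are due to Merle--Zaag \cite{MZa,MZb}, and they hold without monotonicity in time. They rest on the weighted energy of Giga--Kohn \cite{GK} and on a classification of self-similar solutions. Extensions to nonlinearities without scale invariance are studied in \cite{CS,Ch}. Outside the subcritical range some hypothesis is needed. For instance, $f=e^u$ admits nonconstant self-similar blow-up profiles when $3\le n\le9$ \cite{FP}.

For time-increasing solutions with $f=u^q$ on convex domains, Choi--Huang \cite{CH} proved for all $q>1$ that the rescaled solution converges to a constant at each blow-up point. See also \cite{WWW} on supercritical powers. For $f=e^u$, the corresponding limit was obtained for radial solutions in \cite{BBE} and for $n\le2$ in \cite{Li}. To our knowledge it was open for nonradial solutions in dimension $n\ge3$, and the uniform estimates of Theorem~\ref{thm:convex} are new for supercritical powers as well.

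Our proof uses no energy, so it needs neither scale invariance nor a restriction on $n$. The integral estimate shows that blow-up limits are convex in space. They are also bounded above, and hence constant in space. Convexity of blow-up limits was used in a related way for wave equations by Caffarelli--Friedman \cite{CF}. For the logarithmic rate we borrow the other idea of \cite{LNZ}, which originates in \cite{BHS}: a spare quadratic term in an evolution inequality improves the pinching as the solution grows. We produce that term by a first-order correction of Li--Yau type (cf.\ \cite{LY,ACCM}), and we exploit it as in the Hamilton--Ivey estimate \cite{Ham}.

\subsection{Consequences of the main estimates}

The two theorems determine the leading behavior at each singular point. Write $u(x,T):=\lim_{t\to T}u(x,t)$ and $F(b):=0$.

\begin{cor}\label{cor:local}
In the setting of Theorem~\ref{thm:convex}, let $x_0\in S$. Then
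\begin{equation}\label{eq:limit}
\lim_{t\to T}\frac{F\big(u(x_0+y\sqrt{T-t},t)\big)}{T-t}=a(x_0)>0
\end{equation}
locally uniformly in $y\in\R^n$. Moreover, for $x$ near $x_0$,
\begin{equation}\label{eq:profile}
F(u(x,T))\le C\,\frac{|x-x_0|^2}{\big|\log|x-x_0|\big|}.
\end{equation}
\end{cor}

\begin{cor}\label{cor:rate}
If $a\equiv\lambda$ is constant, then for $t$ near $T$,
\[
1-\frac{C}{|\log(T-t)|}\le\frac{F(U(t))}{\lambda(T-t)}\le1 .
\]
\end{cor}

For the ignition model $u_t=\Delta u+\lambda e^u$, on any smooth bounded domain of any dimension, every hot spot $x_0$ is therefore an interior point at which
\[
u(x_0,t)+\log(\lambda(T-t))\to0,\qquad u(x,T)\ge-2\log|x-x_0|+\log\big|\log|x-x_0|\big|-C.
\]
For the MEMS model with a smooth profile, $(1-u(x_0,t))^3\sim3a(x_0)(T-t)$ at every touchdown point.

The two sides of \eqref{eq:profile} are comparable for the radial solutions studied in \cite{BB}. An improvement of Theorem~\ref{thm:convex}(2) by a factor $o(1)$ would improve \eqref{eq:profile} in the same way, so the logarithmic rate is sharp.

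Section~\ref{sec:compact} proves the integral estimate and Theorem~\ref{thm:compact}, of which Corollary~\ref{cor:MEMS} is a special case. Section~\ref{sec:convex} proves Theorem~\ref{thm:convex}, and Section~\ref{sec:cons} proves Corollaries~\ref{cor:local} and~\ref{cor:rate}. Section~\ref{sec:ques} poses some questions. Elementary facts about $f$ are collected in Appendix~\ref{app}.

\section{\textbf{Compactness of the blow-up set}}\label{sec:compact}

\textit{On notation.} From now on $u$ is a time-increasing blow-up solution, and
\[
w:=u_t,\quad V:=af'(u),\quad \LL:=\partial_t-\Delta-V,\quad \tau:=F(u),\quad r:=T-t,\quad m:=1/\delta .
\]
We often write $f,f',\dots$ for $f(u),f'(u),\dots$. Positive constants $c,C$ may depend on the solution. We use the maximum principle, the Harnack inequality, and the $W^{2,1}_p$ and Schauder estimates for linear parabolic equations \cite{Lie}. For $t>0$, the function $w$ is continuous up to $\partial\Omega$, vanishes there, and solves $\LL w=0$. Since $u$ blows up, the strong maximum principle gives $u>0$ and $w>0$ in $\Omega\times(0,T)$.

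\subsection{Pointwise estimate}

We first need the analogue of the pinching condition $|A|\le LH$. The comparison of $u_t$ with $f(u)$ is due to Friedman--McLeod \cite{FM}. When $f(0)>0$, their comparison function has the wrong sign on $\partial\Omega$. We correct this by changing $f$ at low heights and starting close to time $T$.

\begin{lemma}\label{lem:pinch}
There are $t_0\in(0,T)$, $s_1\in[s_*,b)$ with $s_1>U(t_0)$, and $L\ge1$ such that
\begin{equation}\label{eq:pinch}
f(u)\le Lw\quad\text{and}\quad\tau\ge r/L\qquad\text{wherever }u\ge s_1 .
\end{equation}
Consequently, on $\overline\Omega\times[t_0,T)$,
\begin{equation}\label{eq:V}
f'(u)\le C/r\qquad\text{and}\qquad V\le C(1+w^m).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:g} there is a convex function $g$ with $g(0)<0$ and $g=f+1$ on $[s_1,b)$, for some $s_1\ge s_*$. We compute
\[
\LL\big(g(u)\big)=a\,(g'f-f'g)-g''|\nabla u|^2 .
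\]
The function $g'f-f'g+f'$ vanishes on $[s_1,b)$ and is bounded on $[0,s_1]$. Hence $\LL(g(u))\le C_0-V$ for some $C_0>0$. Choose $t_0\in(0,T)$ with $C_0(T-t_0)\le1$, and set
\[
Z:=Lw-g(u)+C_0(t-t_0).
\]
For $t\ge t_0$ we have $\LL Z\ge V\big(1-C_0(t-t_0)\big)\ge0$, and $Z>0$ on $\partial\Omega$. The set where $g(u(\cdot,t_0))\ge0$ is compact in $\Omega$, so $Z(\cdot,t_0)\ge0$ if $L$ is large. The maximum principle gives $Z\ge0$.

Increase $s_1$ so that $s_1>U(t_0)$. Where $u\ge s_1$ we then have $t>t_0$ and $f+1\le Lw+1$. This is the first inequality of \eqref{eq:pinch}. It gives $\partial_t\tau\le-1/L$ at the same point $x$ for all later times. Integrating up to $T$ and using $\tau>0$ gives the second inequality. Finally, \eqref{eq:V} follows from \eqref{eq:pinch} and \eqref{eq:A1} where $u\ge s_1$, and from $f'(u)\le f'(s_1)$ elsewhere.
\end{proof}

At a spatial maximum $\Delta u\le0$, so $U'\le\|a\|_\infty f(U)$ almost everywhere. Together with \eqref{eq:pinch}, this gives
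\begin{equation}\label{eq:typeI}
r/L\le F(U(t))\le\|a\|_\infty\,r\qquad\text{for $t$ near $T$}.
\end{equation}

\subsection{Integral estimate}

The next proposition will be applied first to the Laplacian and then to a single second derivative. For an orthogonal projection $P$ of $\R^n$, write $\Delta_Pu:=\operatorname{div}(P\nabla u)$.

\begin{prop}\label{prop:integral}
Let $D\subset\Omega$ be open and let $Y\in C^{2,1}(D\times[t_0,T))$. Suppose that, for each $t'<T$, the set $\{Y>0,\ t\le t'\}$ lies in a compact subset of $D\times[t_0,t']$. Suppose also that there are $c_1,C_1>0$ such that, on $\{Y>0\}$,
\begin{equation}\label{eq:hyp}
\LL Y\le-c_1f''\,|P\nabla u|^2+C_1w\qquad\text{and}\qquad Y\le-\Delta_Pu+C_1 .
\end{equation}
Then for every $\eps>0$ there is $C_\eps$ such that $Y\le\eps w+C_\eps$ on $D\times[t_0,T)$.
\end{prop}

\begin{proof}
Fix $\eps>0$, and choose $t_1\in[t_0,T)$ with $C_1(T-t_1)\le\eps$. Since $Y$ is bounded above on $D\times[t_0,t_1]$, we may work on $[t_1,T)$. Set
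\[
X:=Y-\eps w-C_1(t-t_1)w .
\]
Because $\LL((t-t_1)w)=w$, we have $\LL X\le-c_1f''|P\nabla u|^2$ on $\{X>0\}$. In particular, $X/w$ is a subsolution of $\partial_t-\Delta-2\nabla\log w\cdot\nabla$ on that set. The maximum principle gives $X\le L_1w$ for some $L_1>0$.

\smallskip
\emph{Step 1: the evolution inequality.} Let $\sigma\in(0,\frac12]$ and $p\ge8/\sigma$. Define
\[
G=G_\sigma:=\frac{\max\{X,0\}}{w^{1-\sigma}},\qquad v:=G^{p/2},\qquad E:=\frac{f''|P\nabla u|^2}{w},\qquad c_2:=\frac{c_1}{L_1}.
\]
We have
\[
(\partial_t-\Delta)w^{1-\sigma}=(1-\sigma)\big(V+\sigma|\nabla\log w|^2\big)w^{1-\sigma}.
\]
On $\{X>0\}$ we also have $w^{\sigma-1}=G/X\ge G/(L_1w)$. The quotient rule and Young's inequality give, on this set,
\begin{align*}
(\partial_t-\Delta)G&\le\sigma VG-c_2EG-\sigma(1-\sigma)G|\nabla\log w|^2+2(1-\sigma)\nabla\log w\cdot\nabla G\\
&\le\sigma VG-c_2EG-\frac\sigma4G|\nabla\log w|^2+\frac2\sigma\frac{|\nabla G|^2}{G}.
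\end{align*}
Now $p-1-2/\sigma\ge p/4$ and $|\nabla v|^2=\frac{p^2}4G^{p-2}|\nabla G|^2$. Therefore the $C^{2,1}$ function $v^2=G^p$ satisfies, everywhere,
\begin{equation}\label{eq:evol}
(\partial_t-\Delta)v^2\le\sigma pVv^2-\mathcal E,\qquad\mathcal E:=c_2pEv^2+v^2|\nabla\log w|^2+|\nabla v|^2 .
\end{equation}

\smallskip
\emph{Step 2: a Poincar\'e inequality.} Choose $s_2\ge s_1$ with $\eps f(s_2)\ge2LC_1$, and put
\[
\chi:=\max\{f'(u)-f'(s_2),0\}.
\]
Where $\chi v\ne0$ we have $u>s_2$ and $Y>\eps w$. There \eqref{eq:hyp} and \eqref{eq:pinch} give
\[
-\Delta_Pu\ge\eps w-C_1\ge\frac\eps2w .
\]
Also, \eqref{eq:F} and \eqref{eq:pinch} give $\chi^2\le ff''/\delta\le(L/\delta)f''w$ there, and so
\[
\frac{\chi|P\nabla u|}{w}\le\sqrt{L/\delta}\;E^{1/2}.
\]
Since $v(\cdot,t)$ has compact support in $D$, we may integrate by parts at each time:
\begin{align*}
\frac\eps2\int\chi v^2&\le-\int\frac{\chi v^2}{w}\,\Delta_Pu=\int P\nabla u\cdot\nabla\Big(\frac{\chi v^2}{w}\Big)\\
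&\le\int Ev^2+\sqrt{L/\delta}\int E^{1/2}v\,\big(2|\nabla v|+v|\nabla\log w|\big).
\end{align*}
Young's inequality with weight $\sqrt p$ now yields
\begin{equation}\label{eq:poincare}
\int\chi v^2\le\frac{C_2}{\sqrt p}\int\mathcal E ,
\end{equation}
where $C_2$ does not depend on $p$ or $\sigma$.

\smallskip
\emph{Step 3: integral bounds.} We have $V\le\|a\|_\infty(f'(s_2)+\chi)$. Suppose that
\begin{equation}\label{eq:range}
\sigma\le\frac12\qquad\text{and}\qquad8\le\sigma p\le\frac{\sqrt p}{C_2\|a\|_\infty}.
\end{equation}
Then \eqref{eq:evol} and \eqref{eq:poincare} give $\frac d{dt}\int v^2\le\sigma p\|a\|_\infty f'(s_2)\int v^2$. Hence
\[
\sup_{t_1\le t<T}\int G_\sigma^p<\infty
\]
for every pair $(\sigma,p)$ satisfying \eqref{eq:range}.

\smallskip
\emph{Step 4: the pointwise bound.} Put $\sigma=8/p$ and $\sigma'=(8+m)/p$. Take $p$ so large that both $(\sigma,np)$ and $(\sigma',np)$ satisfy \eqref{eq:range}. By \eqref{eq:evol} and \eqref{eq:V},
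\[
(\partial_t-\Delta)G_\sigma^p\le8VG_\sigma^p\le C\big(G_\sigma^p+G_{\sigma'}^p\big).
\]
By Step 3, the right side is bounded in $L^n(\R^n)$ uniformly in time, after extension by zero. The Gaussian heat kernel at time $t$ has norm $Ct^{-1/2}$ in the dual of $L^n(\R^n)$. Duhamel's formula therefore gives
\[
G_\sigma^p(x,t)\le\max G_\sigma^p(\cdot,t_1)+C\int_{t_1}^t(t-t')^{-1/2}\,dt'\le C .
\]
Thus $X\le Cw^{1-\sigma}\le\eps w+C$, and so $Y\le3\eps w+C$. Since $\eps$ was arbitrary, the proposition follows.
\end{proof}

The first application holds on all of $\Omega$.

\begin{cor}\label{cor:trace}
For every $\eps>0$ there is $C_\eps$ such that $-\Delta u\le\eps f(u)+C_\eps$ on $\Omega\times[t_0,T)$.
\end{cor}

\begin{proof}
Fix $\kappa>0$ and a positive function $\mu\in C^\infty(\overline\Omega)$ with $|\mu-a|\le\kappa$. Let $g$ be given by Lemma~\ref{lem:g} with $g<0$ on $[0,s_1]$, and set
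\[
Y:=\mu\,g(u)-(1+\kappa L)w .
\]
On $\{Y>0\}$ we have $u>s_1$. This gives the compactness hypothesis of Proposition~\ref{prop:integral} with $D=\Omega$, and it makes \eqref{eq:pinch} available. We compute
\[
\LL Y=\mu a(g'f-f'g)-\mu g''|\nabla u|^2-2g'\,\nabla\mu\cdot\nabla u-g\,\Delta\mu .
\]
On $[s_1,b)$ we have
\[
g'f-f'g\le Cf,\qquad|g|\le Cf,\qquad(g')^2\le Cff'',\qquad g''\ge f''/2 .
\]
Indeed, the last bound is part of Lemma~\ref{lem:g}. The others are clear on compact subintervals, and near $b$ they follow from $g=f+1$ and \eqref{eq:F}. Hence, on $\{Y>0\}$,
\[
\LL Y\le-\tfrac14(\min\mu)f''|\nabla u|^2+Cw .
\]
On the same set, $g\le f+1$ gives
\[
Y\le af-w+\kappa(f-Lw)+\max\mu\le-\Delta u+\max\mu .
\]
Proposition~\ref{prop:integral} with $P=I$ yields $Y\le\kappa w+C$. Since $g\ge f-C$, this means that
\[
-\Delta u=af-w\le\kappa f+\kappa(L+1)w+C .
\]
Wherever the left side is positive, $w\le\|a\|_\infty f$. It remains to take $\kappa$ small.
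\end{proof}

\subsection{Exclusion of boundary blow-up}

Let $\Gamma:=\partial\Omega\cup\{a=0\}$. By \eqref{eq:V}, the scale-invariant quantity $rV$ is bounded. We show that it is small in parabolic neighborhoods of $\Gamma$.

\begin{lemma}\label{lem:layer}
For every $\Lambda>0$,
\[
\lim_{t\to T}\ \sup\big\{rV(x,t):\ x\in\overline\Omega,\ \dist(x,\Gamma)\le\Lambda\sqrt r\big\}=0 .
\]
\end{lemma}

\begin{proof}
Near $\{a=0\}$ this follows from \eqref{eq:V} and the continuity of $a$. Let $d:=\dist(\cdot,\partial\Omega)$, and suppose that there are points $(x_k,t_k)$ with
\[
r_k:=T-t_k\to0,\qquad d(x_k)\le\Lambda\sqrt{r_k},\qquad r_kf'(u(x_k,t_k))\ge c .
\]
Write $M_k:=u(x_k,t_k)$ and $U_k:=U(t_k)$. Then $M_k\to b$. By \eqref{eq:A1} and \eqref{eq:typeI},
\[
r_k/L\le F(U_k)\le F(M_k)\le Cr_k .
\]
So $f(U_k)\le Cf(M_k)$ by \eqref{eq:A2}. Next, \eqref{eq:A3} gives $U_k-M_k\le Cr_kf(U_k)$, and \eqref{eq:A4} gives $M_k\ge c\,r_kf(U_k)$. It follows that
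\begin{equation}\label{eq:compare}
U_k+r_kf(U_k)\le C_3M_k ,
\end{equation}
with $C_3$ independent of $k$.

Fix $R>\max\{1,2C_3\}\Lambda$ and put $\rho:=R\sqrt{r_k}$. For large $k$, the function $\omega:=2d/\rho-d^2/\rho^2$ is smooth on the layer $\{0<d<\rho\}$. Since $\Delta d$ is bounded near $\partial\Omega$,
\[
\Delta\omega=-\frac2{\rho^2}+\frac2\rho\Big(1-\frac d\rho\Big)\Delta d\le-\frac1{\rho^2}.
\]
For large $k$, Corollary~\ref{cor:trace} gives
\[
-\Delta u(\cdot,t_k)\le\frac{f(U_k)}{R^2}=\frac{r_kf(U_k)}{\rho^2}.
\]
The elliptic maximum principle on the layer therefore yields $u(\cdot,t_k)\le(U_k+r_kf(U_k))\,\omega$. At $x_k$, this and \eqref{eq:compare} give $M_k\le2C_3\Lambda M_k/R<M_k$, a contradiction.
\end{proof}

The remaining step is a nondegeneracy argument in the spirit of \cite{GK}, carried out for $u_t$.

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
The rate is \eqref{eq:typeI}, and $S$ is closed. It suffices to show that $S\cap\Gamma=\emptyset$.

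Choose $N\ge2$ with $rV\le N/2$ for $t\ge t_0$. Choose $\gamma>0$ with $(m+1)(n+2)\gamma<1$, and then $\Lambda$ with $N^2+2nN\le\gamma\Lambda^2/2$. For $y\in\overline\Omega$, set
\[
\Theta_y:=r^{-\gamma}(1+\varrho)^N,\qquad\varrho:=\frac{|x-y|^2}{\Lambda^2r}.
\]
Direct differentiation gives
\[
\partial_t\Theta_y=\frac{\Theta_y}{r}\Big(\gamma+\frac{N\varrho}{1+\varrho}\Big),\qquad\Delta\Theta_y\le\frac{N^2+2nN}{\Lambda^2r}\,\Theta_y\le\frac{\gamma}{2r}\Theta_y .
\]
Hence $\LL\Theta_y\ge0$ throughout $\Omega$ at every time $t\ge t_0$ at which
\begin{equation}\label{eq:small}
rV<\gamma/2\quad\text{on }\{x\in\overline\Omega:\ |x-y|\le\Lambda\sqrt r\}.
\end{equation}

By Lemma~\ref{lem:layer}, there is $t_1\ge t_0$ such that $rV<\gamma/2$ whenever $t\ge t_1$ and $\dist(x,\Gamma)\le(\Lambda+1)\sqrt r$. Put $K:=(T-t_1)^\gamma\max w(\cdot,t_1)$. If \eqref{eq:small} holds on $[t_1,t')$, then $w\le K\Theta_y$ on $\overline\Omega\times[t_1,t']$ by the maximum principle. In that case \eqref{eq:V} gives, for $t\le t'$ and $|x-y|\le\Lambda\sqrt r$,
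\[
rV\le Cr\big(1+(2^NKr^{-\gamma})^m\big).
\]
Since $m\gamma<1$, the right side is less than $\gamma/2$ for $r\le r_1$, where $r_1\in(0,T-t_1)$ does not depend on $y$.

Now let $\dist(y,\Gamma)\le\sqrt{r_1}$. Condition \eqref{eq:small} holds while $r\ge r_1$, by the choice of $t_1$. By the preceding estimate, it has no first time of failure afterwards. Thus $w(y,t)\le Kr^{-\gamma}$ for all such $y$ and all $t\in[t_1,T)$.

By \eqref{eq:V} and the choice of $\gamma$, both $w$ and $(\partial_t-\Delta)w=Vw$ belong to $L^{n+2}$ on the product of a neighborhood of $\Gamma$ in $\Omega$ with $(t_1,T)$. Recall that $w=0$ on $\partial\Omega$. The local interior and boundary $W^{2,1}_{n+2}$ estimates show that $w$ is bounded near $\Gamma$ up to time $T$. By \eqref{eq:pinch}, so is $f(u)$.
\end{proof}

\section{\textbf{Convexity estimate}}\label{sec:convex}

\textit{On notation.} In this section and the next, $a$ is smooth in $\Omega$, so $u$ is smooth in $\Omega\times(0,T)$. Using Theorem~\ref{thm:compact}, fix an open set $D\supset S$ whose closure is compact in $\{x\in\Omega:a(x)>0\}$. Any sequence along which $u\to b$ accumulates only on $S\times\{T\}$. We write $u_\xi$ for the derivative in the direction of a constant unit vector $\xi$.

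As $w$ is a positive supersolution of the heat equation, $w\ge c$ on $\overline D\times[t_0,T)$. Also $u\ge c$ there. By \eqref{eq:F} and \eqref{eq:pinch}, it follows that $f\le Cw$ and $(f')^2\le Cf''w$ on this set. Differentiating \eqref{eq:main} twice, we get
\begin{equation}\label{eq:uxx}
\LL u_{\xi\xi}=af''u_\xi^2+2a_\xi f'u_\xi+a_{\xi\xi}f\ge\tfrac12af''u_\xi^2-Cw\qquad\text{on }D\times[t_0,T).
\end{equation}

\begin{lemma}\label{lem:almost}
For each $\xi$ and each $\eps>0$, there is $C_\eps$ such that $u_{\xi\xi}\ge-\eps w-C_\eps$ on $D\times[t_0,T)$.
\end{lemma}

\begin{proof}
Choose a smooth function $\psi:\overline D\to[0,1]$ that vanishes near $S$ and equals $1$ near $\partial D$. On the support of $\psi$, both $V$ and $\nabla^2u$ are bounded up to time $T$. Take $K$ larger than the bound for $|\nabla^2u|$, and set $Y:=-u_{\xi\xi}-K\psi$. Then $Y<0$ near $\partial D$, and $Y\le-u_{\xi\xi}$. Moreover $|\LL\psi|\le C\le Cw$. By \eqref{eq:uxx}, Proposition~\ref{prop:integral} applies with $P=\xi\otimes\xi$.
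\end{proof}

We combine this with a point selection argument, as in \cite{Pe,PQS}.

\begin{proof}[Proof of Theorem~\ref{thm:convex}(1)]
Fix $\eps\in(0,1)$, and call a point \emph{good} if \eqref{eq:good} holds there. At a good point, $|\nabla\sqrt\tau|\le\frac12$. Suppose that there are bad points $(x_k,t_k)$ with $\tau_k:=\tau(x_k,t_k)\to0$.

If there is a bad point $(y,t_k)$ with $|y-x_k|\le\sqrt{\tau_k}$ and $\tau(y,t_k)\le\tau_k/4$, replace $x_k$ by $y$ and repeat. The process stops, since $\tau(\cdot,t_k)$ has a positive lower bound. We may thus assume that there is no such point. Integrating the bound for $|\nabla\sqrt\tau|$ along segments, and using $\tau_t\le0$, we obtain
\begin{equation}\label{eq:ball}
\tau(x,t)\ge\tau_k/16\qquad\text{for }|x-x_k|\le\sqrt{\tau_k}/2,\ t\le t_k .
\end{equation}

Put $M_k:=u(x_k,t_k)$ and
\[
u_k(x,t):=\frac{u(x_k+\sqrt{\tau_k}\,x,\ t_k+\tau_kt)-M_k}{\tau_kf(M_k)} .
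\]
Since $\dist(x_k,S)\to0$, the rescalings of $D\times[t_0,t_k]$ exhaust $\R^n\times(-\infty,0]$. We have
\[
u_k(0,0)=0,\qquad\partial_tu_k\ge0,\qquad(\partial_t-\Delta)u_k=af(u)/f(M_k).
\]
Let $\theta\in(0,1]$. By \eqref{eq:A1}--\eqref{eq:A3} and the monotonicity of $f$ and $f'$, at every point where $\tau\ge\theta\tau_k$ we have
\begin{equation}\label{eq:theta}
u_k\le\theta^{-m},\qquad0\le\frac{f(u)}{f(M_k)}\le\theta^{-m},\qquad0\le\tau_kf'(u)\le\frac1{\delta\theta}.
\end{equation}
By \eqref{eq:ball}, this applies with $\theta=1/16$ on $B_{1/2}$ for $t\le0$. By \eqref{eq:pinch}, it applies everywhere at a rescaled time $t<0$, with $\theta=\min\{1,|t|/L\}$.

Next we bound $u_k$ from below, using the Harnack inequality with bounded right side for $C-u_k$. Applied in $B_{1/2}\times(-4,0]$, it bounds $u_k(0,-1)$ from below. Applied in $B_R\times(-R^2,-1]$ for large $R$, it then bounds $u_k$ from below on $B_{R/2}\times\{-R^2/4\}$. Monotonicity extends this bound to later times.

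So the $u_k$ are locally uniformly bounded on
\[
\mathcal Q:=\big(\R^n\times(-\infty,0)\big)\cup\big(B_{1/2}\times\{0\}\big).
\]
By the last bound in \eqref{eq:theta}, the source term is a uniformly Lipschitz function of $x$ and $u_k$ on compact subsets of $\mathcal Q$. The $W^{2,1}_p$ and Schauder estimates give a subsequence converging in $C^{2,1}_{\rm loc}(\mathcal Q)$ to a limit $u_\infty$.

For each $\xi$ and each $\eta>0$, Lemma~\ref{lem:almost} gives
\[
\partial_\xi^2u_k\ge-\eta\,\partial_tu_k-C_\eta/f(M_k).
\]
Letting $k\to\infty$ and then $\eta\to0$, we find that $u_\infty(\cdot,t)$ is convex for each $t<0$. It is bounded above on $\R^n$ by \eqref{eq:theta}, so it is constant. By continuity, $\nabla u_\infty$ and $\nabla^2u_\infty$ vanish at $(0,0)$. On the other hand,
\[
\nabla^2u_k(0,0)=\frac{\nabla^2u}{f(u)}(x_k,t_k),\qquad|\nabla u_k(0,0)|^2=\frac{|\nabla u|^2}{f(u)^2F(u)}(x_k,t_k).
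\]
So $(x_k,t_k)$ is good for large $k$, a contradiction. The last assertion of (1) follows from \eqref{eq:main}, since $a\ge c$ on $D$.
\end{proof}

To obtain the rate, we use the gradient bound just proved to create an absorbing quadratic term.

\begin{proof}[Proof of Theorem~\ref{thm:convex}(2)]
Let $h:=fF$. Then $h'=f'F-1$ and $h''=f''F-f'/f$. By \eqref{eq:F} and \eqref{eq:A1}, on $[s_*,b)$ we have
\[
|h'|\le C,\qquad|h''|\le C/h,\qquad f'\le Cf/h,\qquad f''\ge\delta^3f/h^2 .
\]
By part (1), we can choose $s_3\ge s_1$ so that $\mathcal R:=\{u\ge s_3\}$ lies in $D\times(t_0,T)$ and, on $\mathcal R$,
\[
|\nabla^2u|\le f,\qquad|\nabla u|^2\le fh,\qquad cf\le w\le Cf,\qquad\log w\ge2 .
\]
We work on $\mathcal R$ and write $h$ for $h(u)$. All constants below are independent of $\xi$.

Since $\LL u_\xi=a_\xi f$ and $(\partial_t-\Delta)h=ah'f-h''|\nabla u|^2$, we have
\begin{align*}
\LL\Big(\frac{u_\xi^2}{h}\Big)&=\frac{Vu_\xi^2+2a_\xi fu_\xi}{h}-\frac{u_\xi^2}{h^2}\big(ah'f-h''|\nabla u|^2\big)-2h\Big|\nabla\frac{u_\xi}h\Big|^2\\
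&\le C\frac{fu_\xi^2}{h^2}+Cf-2h\Big|\nabla\frac{u_\xi}h\Big|^2 .
\end{align*}
Set $Z:=u_{\xi\xi}-\eta u_\xi^2/h$ for a small constant $\eta>0$. Combining the last inequality with \eqref{eq:uxx}, we obtain
\[
\LL Z\ge c\Big(\frac{fu_\xi^2}{h^2}+h\Big|\nabla\frac{u_\xi}h\Big|^2\Big)-Cf .
\]
Now $Z=h\,\partial_\xi(u_\xi/h)+(h'-\eta)u_\xi^2/h$, and $u_\xi^4\le fh\,u_\xi^2$. So $Z^2/h$ is bounded by a constant times the expression in parentheses, and
\begin{equation}\label{eq:quadratic}
\LL Z\ge c\,Z^2/h-Cf .
\end{equation}

The function $\phi(w):=w/\log w$ is concave where $\log w\ge2$. Hence
\[
\LL\big(\phi(w)\big)\ge-V(\phi-w\phi')=-\frac{Vw}{\log^2w}.
\]
We claim that $Z+K\phi(w)>0$ on $\mathcal R$ if $K$ is large. This holds on $\{u=s_3\}$, where $Z$ is bounded. The sets $\mathcal R\cap\{t\le t'\}$ are compact for $t'<T$. So if the claim fails, there is a first zero, and $u>s_3$ there. At this point, \eqref{eq:quadratic} gives
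\begin{align*}
0\ge\LL\big(Z+K\phi(w)\big)&\ge\frac{cK^2w^2}{h\log^2w}-\frac{CKfw}{h\log^2w}-Cf\\
&\ge f\,\Big(\frac{c'K^2-C'K}{F\log^2w}-C\Big).
\end{align*}
By \eqref{eq:A2}, $w\le Cf\le CF^{-m}$, so $F\log^2w$ is bounded. The right side is therefore positive for large $K$, which is a contradiction. We conclude that
\[
u_{\xi\xi}\ge Z\ge-\frac{Kw}{\log w}\ge-\frac{Cf}{\log f}
\]
wherever $u$ is close enough to $b$.
\end{proof}

\section{\textbf{Consequences of the compactness and convexity estimates}}\label{sec:cons}

In terms of $\tau$, Theorem~\ref{thm:convex}(1) says that
\begin{equation}\label{eq:tau}
\partial_t\tau+a\to0\quad\text{and}\quad\nabla\sqrt\tau\to0\qquad\text{uniformly as }\tau\to0 .
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
By \eqref{eq:tau}, for small $\eta>0$ the function $\min\{\sqrt\tau,\eta\}$ is $1$-Lipschitz in $x$ at every time. Since $x_0\in S$ and $\tau_t\le0$, it follows that $\tau(x_0,t)\to0$. Integrating \eqref{eq:tau} in time gives $\tau(x_0,t)=(a(x_0)+o(1))r$. The gradient statement in \eqref{eq:tau} then gives \eqref{eq:limit}.

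For \eqref{eq:profile}, fix $t$ close to $T$. Let $B$ be the closed ball of radius $r^{1/4}$ about $x_0$, and let $M:=\max_Bu(\cdot,t)$. By the Lipschitz bound, $\tau=o(1)$ on $B\times[t,T)$ as $r\to0$. Hence $\partial_t\tau=-a(x_0)+o(1)$ there. Integrating and using $\tau>0$, we get $\tau(\cdot,t)\ge(a(x_0)-o(1))r$ on $B$. Thus
\[
F(M)=(a(x_0)+o(1))\,r,\qquad M-u(x_0,t)\le o(1)\,rf(M),
\]
where the second relation follows from \eqref{eq:A3}.

By \eqref{eq:A2}, $\log f(M)\ge c|\log r|$. So Theorem~\ref{thm:convex}(2) gives
\[
\nabla^2u(\cdot,t)\ge-\frac{Cf(M)}{|\log r|}\,I\qquad\text{on }B.
\]
Fix a small $\theta>0$, and let $|y|^2\le\theta r|\log r|$. Then $x_0\pm y\in B$, and
\[
u(x_0+y,t)\ge2u(x_0,t)-u(x_0-y,t)-C\theta rf(M)\ge M-\big(C\theta+o(1)\big)\,rf(M).
\]
If $\theta$ is small enough, \eqref{eq:A4} shows that $\tau(x_0+y,t)\le2F(M)\le Cr$. The same bound holds at all later times. Given a small $y\neq0$, choose $r$ with $|y|^2=\theta r|\log r|$. Then $r\le C|y|^2/|\log|y||$, which proves \eqref{eq:profile}.
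\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rate}]
The upper bound is \eqref{eq:typeI}. Let $x$ be a maximum point of $u(\cdot,t)$. On $\{x\}\times[t,T)$ we have $\tau\le\lambda r$, and hence $\log f(u)\ge c|\log r|$ by \eqref{eq:A2}. The trace of the inequality in Theorem~\ref{thm:convex}(2) gives $\partial_t\tau\le-\lambda+C/|\log r|$ on this segment. Integrating up to $T$ and using $\tau>0$ gives the lower bound.
\end{proof}

\section{\textbf{Some open questions on time-increasing blow-up}}\label{sec:ques}

We close with three questions that the arguments above do not answer.

\begin{ques}
Does the two-sided bound $|\nabla^2u|\le Cf(u)/\log f(u)$ hold in the setting of Theorem~\ref{thm:convex}?

We obtain this rate only from below. From above we prove $o(f(u))$.
\end{ques}

\begin{ques}
Can the upper bound in \eqref{eq:F} be removed?

It plays no role in the Poincar\'e inequality \eqref{eq:poincare}. It enters when we pass from integral to pointwise bounds, and when we compare the values of $f$ at different heights.
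\end{ques}

\begin{ques}
Suppose that $\Omega$ is convex, $a$ is constant and $u(\cdot,0)=0$. Is $S$ a single point?

This would be the counterpart of Huisken's theorem \cite{H84} for convex hypersurfaces. Our estimates bound $\nabla^2u$ from below, whereas isolating a blow-up point calls for a quantitative form of concavity.
\end{ques}

\appendix
\section{Elementary properties of the nonlinearity}\label{app}

\begin{lemma}
We have $f'(s)\to\infty$ as $s\to b$, and $F$ is finite on $(0,b)$. For $s_*\le s\le s'<b$, with $m=1/\delta$,
\begin{gather}
\delta\le f'(s)F(s)\le m,\qquad f'(s)\le Cf(s)^m,\label{eq:A1}\\
\Big(\frac{F(s)}{F(s')}\Big)^{\delta}\le\frac{f(s')}{f(s)}\le\Big(\frac{F(s)}{F(s')}\Big)^{m},\label{eq:A2}\\
f(s)\big(F(s)-F(s')\big)\le s'-s\le f(s')\big(F(s)-F(s')\big).\label{eq:A3}
\end{gather}
If $s$ is close to $b$ and $\hat s$ is defined by $F(\hat s)=2F(s)$, then
\begin{equation}\label{eq:A4}
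s\ge s-\hat s\ge2^{-m}f(s)F(s).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:F}, $\delta(\log f)'\le(\log f')'\le m(\log f)'$. Thus $cf^\delta\le f'\le Cf^m$ on $[s_*,b)$, and $f'\to\infty$. Integrating $\delta/f\le f''/(f')^2\le m/f$ over $(s,b)$ gives $\delta F\le1/f'\le mF$. This proves the finiteness of $F$ and \eqref{eq:A1}.

Since $(\log f)'=-f'F\,(\log F)'$, we obtain \eqref{eq:A2}. The monotonicity of $f$ gives \eqref{eq:A3}. Applying \eqref{eq:A2} and \eqref{eq:A3} to the pair $\hat s<s$ gives \eqref{eq:A4}.
\end{proof}

\begin{lemma}\label{lem:g}
For every $s_0\in(0,b)$ there is a function $g\in C^1([0,b))$, smooth on $(0,b)$, such that
\[
g<0\text{ on }[0,s_0],\qquad g=f+1\text{ near }b,\qquad f-C\le g\le f+1,\qquad g''\ge f''/2 .
\]
\end{lemma}

\begin{proof}
Since $f'\to\infty$, we have $\int_{s_0}^b(z-s_0)f''(z)\,dz=\infty$. So there is $\psi\in C_c^\infty((s_0,b))$ with $0\le\psi\le\frac12$ and
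\[
\int_{s_0}^b(z-s_0)\psi(z)f''(z)\,dz>f(s_0)+1 .
\]
Define
\[
g(s):=f(s)+1-\int_s^b(z-s)\psi(z)f''(z)\,dz .
\]
Then $g''=(1-\psi)f''$, and the other properties follow directly.
\end{proof}

\begin{thebibliography}{ACCM21}

\bibitem[ACCM21]{ACCM} G. Ascione, D. Castorina, G. Catino and C. Mantegazza, \emph{A matrix Harnack inequality for semilinear heat equations}, arXiv:2107.13846.

\bibitem[BB92]{BB} J. Bebernes and S. Bricher, \emph{Final time blowup profiles for semilinear parabolic equations via center manifold theory}, SIAM J. Math. Anal. 23 (1992).

\bibitem[BBE87]{BBE} J. Bebernes, A. Bressan and D. Eberly, \emph{A description of blowup for the solid fuel ignition model}, Indiana Univ. Math. J. 36 (1987).

\bibitem[BE89]{BE} J. Bebernes and D. Eberly, \emph{Mathematical problems from combustion theory}, Springer, 1989.

\bibitem[BHS11]{BHS} S. Brendle, G. Huisken and C. Sinestrari, \emph{Ancient solutions to the Ricci flow with pinched curvature}, Duke Math. J. 158 (2011).

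\bibitem[CF86]{CF} L. Caffarelli and A. Friedman, \emph{The blow-up boundary for nonlinear wave equations}, Trans. Amer. Math. Soc. 297 (1986).

\bibitem[Ch26]{Ch} L. D. Chabi, \emph{Refined blow-up behavior for semilinear heat equations with arbitrarily fast growing nonlinearities}, arXiv:2610.20013.

\bibitem[CS25]{CS} L. D. Chabi and Ph. Souplet, \emph{Refined behavior and structural universality of the blow-up profile for the semilinear heat equation with non scale invariant nonlinearity}, Math. Ann. (2025).

\bibitem[CH24]{CH} K. Choi and J. Huang, \emph{Self-similar solutions of semilinear heat equations with positive speed}, preprint (2024).

\bibitem[EGG10]{EGG} P. Esposito, N. Ghoussoub and Y. Guo, \emph{Mathematical analysis of partial differential equations modeling electrostatic MEMS}, Courant Lecture Notes 20, Amer. Math. Soc., 2010.

\bibitem[ES19]{ES} C. Esteve and Ph. Souplet, \emph{No touchdown at points of small permittivity and nontrivial touchdown sets for the MEMS problem}, Adv. Differential Equations 24 (2019).

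\bibitem[FP08]{FP} M. Fila and A. Pulkkinen, \emph{Nonconstant selfsimilar blow-up profile for the exponential reaction-diffusion equation}, Tohoku Math. J. 60 (2008).

\bibitem[FM85]{FM} A. Friedman and B. McLeod, \emph{Blow-up of positive solutions of semilinear heat equations}, Indiana Univ. Math. J. 34 (1985).

\bibitem[GK89]{GK} Y. Giga and R. V. Kohn, \emph{Nondegeneracy of blowup for semilinear heat equations}, Comm. Pure Appl. Math. 42 (1989).

\bibitem[GS15]{GS} J.-S. Guo and Ph. Souplet, \emph{No touchdown at zero points of the permittivity profile for the MEMS problem}, SIAM J. Math. Anal. 47 (2015).

\bibitem[Ham95]{Ham} R. Hamilton, \emph{The formation of singularities in the Ricci flow}, Surveys in Differential Geometry II, International Press, 1995.

\bibitem[H84]{H84} G. Huisken, \emph{Flow by mean curvature of convex surfaces into spheres}, J. Differential Geom. 20 (1984).

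\bibitem[HS99]{HS99} G. Huisken and C. Sinestrari, \emph{Convexity estimates for mean curvature flow and singularities of mean convex surfaces}, Acta Math. 183 (1999).

\bibitem[La86]{La} A. A. Lacey, \emph{Global blow-up of a nonlinear heat equation}, Proc. Roy. Soc. Edinburgh Sect. A 104 (1986).

\bibitem[LNZ25]{LNZ} T.-K. Lee, K. Naff and J. Zhu, \emph{Planarity and convexity for pinched ancient solutions of mean curvature flow}, arXiv preprint (2025).

\bibitem[LY86]{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).

\bibitem[Lie96]{Lie} G. M. Lieberman, \emph{Second order parabolic differential equations}, World Scientific, 1996.

\bibitem[Liu89]{Li} W. Liu, \emph{The blow-up rate of solutions of semilinear heat equations}, J. Differential Equations 77 (1989).

\bibitem[MZ98a]{MZa} F. Merle and H. Zaag, \emph{Optimal estimates for blowup rate and behavior for nonlinear heat equations}, Comm. Pure Appl. Math. 51 (1998).

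\bibitem[MZ98b]{MZb} F. Merle and H. Zaag, \emph{Refined uniform estimates at blow-up and applications for nonlinear heat equations}, Geom. Funct. Anal. 8 (1998).

\bibitem[Pe02]{Pe} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[PQS07]{PQS} P. Pol\'a\v cik, P. Quittner and Ph. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems. Part II: Parabolic equations}, Indiana Univ. Math. J. 56 (2007).

\bibitem[WWW25]{WWW} K. Wang, J. Wei and K. Wu, \emph{A Liouville theorem for supercritical Fujita equation and its applications}, arXiv:2501.03574.

\end{thebibliography}

\end{document}
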